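\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\red}{\operatorname{red}}

\begin{document}

\title[Even-dimensional links are slice]{Even-Dimensional Links Are Slice, and Unitary Representations Extend in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Abstract}}

{\small
This paper proves that every smooth link of even-dimensional spheres in codimension two is slice. In particular, every link of $2$-spheres in $S^4$ bounds disjoint $3$-disks in $D^5$. The case of one component is Kervaire's theorem of 1965.

The same method frees the extension theorem of Cappell and Miller from its restriction to dimension three. Let $M$ be a connected finite complex with $H_2(M;\Q)=0$, and let $S$ be a connected subcomplex with free fundamental group whose first rational homology injects into that of $M$. Then every representation of $\pi_1(S)$ in a compact connected Lie group extends to $\pi_1(M)$. It also follows that the Vogel localization of a bouquet of circles is aspherical, and that Levine's algebraic closure of a free group is residually nilpotent.

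All of these rest on a finiteness theorem. A finitely generated, residually $p$ group with free pro-$p$ completion is virtually free-by-cyclic and has a finite classifying space.

The applications are stated in \S 1 and their history is recalled in \S 2. The results on groups are stated in \S 3, and the splitting behind them is constructed in \S 4. The finiteness and extension theorems are proved in \S 5, the slice disks are produced in \S 6, and \S 7 treats localization.
}

\section{Some applications to links and to representations}

Cappell and Miller \cite{CM} showed that a flat unitary bundle over a subsurface $S$ of the connected boundary of a three-manifold $M$ extends over $M$, provided that $S\subset M$ is an isomorphism on first rational homology. They were interested in how closely a homology cobordism resembles a product, and in whether their results have counterparts in group theory. Up to homotopy, their situation is a homology equivalence from a bouquet of circles to a finite complex. Nearly the same situation arises for the meridians in the exterior of a link, and it is central to link concordance. This section states three theorems about it, none of which restricts the dimension.

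An \emph{$n$-link} is a smooth oriented submanifold $L=L_1\cup\dots\cup L_m$ of $S^{n+2}$ whose components are diffeomorphic to $S^n$. It is \emph{slice} if its components bound disjoint, smoothly embedded $(n+1)$-disks in $D^{n+3}$.

\begin{thm}\label{slice}
For every even $n\ge2$, every $n$-link is slice.
\end{thm}

\begin{thm}\label{extension}
Let $M$ be a connected finite CW complex with $H_2(M;\Q)=0$. Let $S$ be a connected subcomplex such that $\pi_1(S)$ is free and
$$H_1(S;\Q)\longrightarrow H_1(M;\Q)$$
is injective. Let $K$ be a compact connected Lie group, for example a unitary or special unitary group. Then every representation $\pi_1(S)\to K$ extends to $\pi_1(M)$.
\end{thm}

Theorem \ref{extension} contains \cite[Theorem 1.1]{CM}. It shows, for instance, that the holonomies of a flat bundle around chosen meridians of a $2$-link can be prescribed at will. Freeness cannot simply be dropped: take $S$ to be the Poincar\'e sphere and $M$ its cone.

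From now on, $Y$ denotes a bouquet of $m\ge1$ circles and $F=\pi_1(Y)$. The lower central series of a group $G$ is written $\gamma_kG$, with $\gamma_\omega G=\bigcap_k\gamma_kG$ and $\gamma_{\omega+1}G=[G,\gamma_\omega G]$. The homotopy-theoretic invariants of link concordance take their values in the Vogel localization $EY$, whose definition is recalled in \S 7. Its fundamental group is Levine's algebraic closure $\widehat F$.

\begin{thm}\label{vogel}
The space $EY$ is aspherical. The group $\widehat F$ is residually nilpotent, and $H_j(\widehat F;\Z)=0$ for all $j\ge2$.
\end{thm}

Recall that a link with $m$ components is a \emph{homology boundary link} if its group maps onto $F$. The characterizations of Levine \cite{Lev} and of Levine, Mio and Orr \cite{LMO} now give the following.

\begin{cor}\label{shb}
\begin{enumerate}
\item Let $L\subset S^3$ be a link all of whose Milnor invariants vanish, and let $G$ be its group. Then $\gamma_\omega G=\gamma_{\omega+1}G$, and $L$ is concordant to a sublink of a homology boundary link.
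\item For every $n\ge2$, every $n$-link is concordant to a sublink of a homology boundary link.
\end{enumerate}
\end{cor}

\section{Historical background on links and homology equivalences}

Kervaire \cite{Ker} proved that even-dimensional knots are slice. His surgery argument applies to links whose components bound disjoint Seifert manifolds; see Cappell and Shaneson \cite{CS}, who studied such links by homology surgery. Cochran \cite{Co1,Co2} treated larger classes, including sublinks of homology boundary links. He also reduced the slicing of a $2$-link to finding a homomorphism from its group to a finitely presented group with suitable homology. The general case remained open; see \cite{Hil}. The surgery in \S 6 follows the strategy of Kervaire and Cochran. What is new is that a suitable group always exists.

Le Dimet \cite{LD}, using a construction of Vogel, separated the concordance problem into a part governed by homology surgery and a part governed by the homotopy type of $EY$. Levine \cite{Lev} described $\widehat F$ by adjoining solutions of equations. He defined an invariant of classical links in $H_3(\widehat F)$, following Milnor's request \cite{Mil1} for transfinite invariants. Whether it could be non-zero was unknown, although Cha and Orr \cite{ChO} found non-trivial transfinite invariants for other three-manifolds. Corollary \ref{shb} cannot be improved to give boundary links, by Cochran and Orr \cite{CO}.

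The theorem of Cappell and Miller uses the degree argument of Gerstenhaber and Rothaus \cite{GR}. That argument needs $M$ to be obtained from $S$, up to homotopy, by adding $1$-cells and homologically independent $2$-cells. The recent theorem that nonsingular systems of equations are solvable over every group \cite{OAI} has the same hypothesis. In higher dimensions there are more equations than unknowns, and this degree is not defined.

The natural candidate for the group sought by Cochran is $G/\gamma_\omega G$, where $G$ is the link group. By Stallings' theorem \cite{St} it is \emph{parafree} in the sense of Baumslag \cite{Bau}: it is residually nilpotent and has the lower central quotients of a free group. The obstacle is that such groups were not known to be finitely presented, or to have the homology of a free group.

The closest earlier work on the algebraic side begins with Kielak's fibering theorem \cite{Kie}. Kielak and Linton \cite{KL}, and then Fisher \cite{Fi}, used it to show that certain groups are virtually free-by-cyclic. Fisher and Klinge \cite{FK} related such results to parafree groups. These criteria assume cohomological dimension two and the vanishing of the second $L^2$-Betti number. The argument of \S 4 also uses Kielak's theorem, but it takes place in a Cayley graph and needs neither assumption.

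\section{Results on groups with free pro-$p$ completion}

\begin{thm}\label{finite}
Let $p$ be a prime. Let $\Gamma$ be a finitely generated, residually $p$ group whose pro-$p$ completion is a free pro-$p$ group of rank $m\ge1$. Then:
\begin{enumerate}
\item A normal subgroup of $p$-power index in $\Gamma$ maps onto $\Z$ with free kernel, possibly of infinite rank.
\item $\Gamma$ has a finite classifying space, and its cohomological dimension is at most two. In particular, $\Gamma$ is finitely presented.
\item $\chi(\Gamma)=1-m$, and $H_j(\Gamma;\Z)=0$ for all $j\ge2$.
\end{enumerate}
\end{thm}

For parafree groups, the vanishing of $H_2$ is the assertion of Baumslag's parafree conjecture. The applications depend just as much on finite presentability, since $\Gamma$ has to be the fundamental group of the exterior of the slice disks. They use the theorem mostly in the following form.

\begin{cor}\label{model}
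Let $G$ be finitely generated, and let $F\to G$ induce isomorphisms $F/\gamma_kF\cong G/\gamma_kG$ for all $k$. Then $\Gamma=G/\gamma_\omega G$ has a finite classifying space $B$, and the induced map $Y\to B$ is an isomorphism on integral homology.
\end{cor}

By Stallings' theorem, the hypothesis on lower central quotients holds whenever $H_1(F;\Z)\cong H_1(G;\Z)$ under this map and $H_2(G;\Z)=0$.

Theorem \ref{finite} comes from a result about a much larger class of groups. Following Agol \cite{Ag}, an \emph{RFRS chain} in a group $G$ is a sequence $G=G_0\supset G_1\supset\cdots$ of normal subgroups of finite index, with trivial intersection, such that each projection $G_j\to G_j/G_{j+1}$ factors through $H_1(G_j;\Z)/\mathrm{torsion}$.

\begin{thm}\label{split}
Let $G$ be a non-trivial finitely generated group with an RFRS chain. Then some term $H$ of the chain has an epimorphism $\varphi:H\to\Z$ whose kernel is the free product of a finitely generated group and a free group.
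\end{thm}

Kielak \cite{Kie} obtained a finitely generated kernel when the first $L^2$-Betti number $b_1^{(2)}(G)$ is zero. Theorem \ref{split} says that in general a free factor accounts for all the failure of finite generation.

\section{Construction of the splitting}

This section proves Theorem \ref{split}. Three facts about a group $G$ as in that theorem are quoted.

\begin{itemize}
\item[(D1)] Each subgroup $H\subset G$ has a Linnell division ring $\D(H)$, with $\Q H\subset\D(H)\subset\D(G)$. This holds because RFRS groups satisfy the Atiyah conjecture; see \cite[\S 4]{Kie}.
\item[(D2)] If $N$ is normal in $H\subset G$, then elements of $H$ in distinct cosets of $N$ are left linearly independent over $\D(N)$; see \cite[Chapter 10]{Lu}.
\item[(D3)] Let $A$ be an endomorphism of a finitely generated free left $\Q G$-module which becomes invertible over $\D(G)$. Then there are a term $H$ of the chain and an epimorphism $\varphi:H\to\Z$ such that $\widehat{\Q H}{}^{\psi}\otimes_{\Q H}A$ is invertible for both $\psi=\varphi$ and $\psi=-\varphi$.
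\end{itemize}

Here $\widehat{\Q H}{}^{\psi}$ is the Novikov ring. It consists of the formal sums $\sum a_hh$ which have only finitely many non-zero terms below each value of $\psi$. Fact (D3) is \cite[Theorem 5.2]{Kie}, applied to the two-term complex $A$. The subgroup produced there is a term of the given chain. The theorem supplies a non-empty open set of classes in $H^1(H;\mathbb R)$, closed under negation, and $\varphi$ is a rescaled non-zero rational class in that set.

\medskip
\textbf{Coloring the Cayley graph.}
Let $\Sigma$ be a finite generating set of $G$, and let $\X$ be the Cayley graph, with $G$ acting on the left. Let $C=(\Q G)^\Sigma$ be its module of rational $1$-chains and $Z\subset C$ the submodule of cycles. Let $V\subset\D(G)^\Sigma$ be the left $\D(G)$-span of $Z$.

By Gaussian elimination there is a subset $\Sigma_1\subset\Sigma$ such that the coordinate projection
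\begin{equation}\label{proj}
\red:V\longrightarrow\D(G)^{\Sigma_1}
\end{equation}
is an isomorphism. Call an edge \emph{red} if its label is in $\Sigma_1$, and \emph{black} otherwise. If $\Sigma_1$ is empty, then $\X$ is a tree, $G$ is free, and the theorem is clear.

Otherwise choose cycles $z_s\in Z$, for $s\in\Sigma_1$, which form a basis of $V$. Their red parts are the rows of a square matrix $A$ over $\Q G$ which is invertible over $\D(G)$. Take $H$ and $\varphi$ from (D3), and put $N=\ker\varphi$.

The group $H$ acts freely on the edges of $\X$, with finitely many orbits. Give each edge $e$ an integer height $\ell(e)$, in such a way that $\ell(he)=\varphi(h)+\ell(e)$ for $h\in H$. The edges of any one height form finitely many $N$-orbits.

\medskip
\textbf{Discarding most red edges.}
The next lemma adapts the truncation argument of Sikorav \cite{Sik}.

\begin{lem}\label{connected}
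For some $c\ge1$, the following $N$-invariant subgraph $\X'\subset\X$ is connected: all vertices, all black edges, and the red edges of height in $[0,c]$.
\end{lem}

\begin{proof}
Let $w_1,\dots,w_l$ be the translates of the $z_s$ by coset representatives of $H$ in $G$. By (D3), each red edge $e$ can be written
$$e=\sum_j\lambda_j\,\red(w_j),\qquad \lambda_j\in\widehat{\Q H}{}^{\varphi}.$$
Obtain $\lambda_j'\in\Q H$ by deleting from $\lambda_j$ the terms on which $\varphi$ exceeds a large constant. Then $z=\sum\lambda_j'w_j$ is a finite cycle, and $\red(z)-e$ involves only edges of height greater than $\ell(e)$.

An edge in the support of a cycle does not separate that support. So the ends of $e$ are joined by a path made of black edges and of red edges higher than $e$. There are finitely many $H$-orbits of edges. Hence, for one constant $c$, these paths can be chosen with all their red edges of height in $(\ell(e),\ell(e)+c]$.

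Using $-\varphi$, and enlarging $c$, the ends of $e$ are also joined by a path whose red edges have height in $[\ell(e)-c,\ell(e))$. Use the first path when $\ell(e)<0$ and the second when $\ell(e)>c$. By induction on the distance from $\ell(e)$ to $[0,c]$, the ends of every red edge are joined in $\X'$.
\end{proof}

\textbf{Locating the remaining cycles.}

\begin{lem}\label{support}
There is a finite set $\mathcal E$ of $N$-orbits of edges of $\X'$ which supports every cycle of $\X'$.
\end{lem}

\begin{proof}
The $\D(N)$-vector space $C_N=\D(N)\otimes_{\Q N}C$ contains $C$ and has one coordinate for each $N$-orbit of edges. By (D2), applied to $N\subset H$ and to $H\subset G$, the natural map $C_N\to\D(G)^\Sigma$ is injective.

Let $V'\subset C_N$ be the $\D(N)$-span of the cycles of $\X'$. Its image in $\D(G)^\Sigma$ lies in $V$. By (\ref{proj}), an element of $V'$ is therefore determined by its red coordinates. But $\X'$ has only finitely many $N$-orbits of red edges. So $V'$ is finite-dimensional, and is spanned by finitely many cycles of $\X'$.

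Let $\mathcal E$ be the set of orbits which meet the supports of those cycles. Every element of $V'$ has coordinate zero at every other orbit.
\end{proof}

\textbf{The tree.}
Let $\X''\subset\X'$ consist of all vertices and of the edges belonging to orbits in $\mathcal E$. By Lemma \ref{support}, every other edge of $\X'$ separates $\X'$. Collapsing each component of $\X''$ to a point therefore turns the connected graph $\X'$ into a tree. The group $N$ acts on this tree without inversions and with trivial edge stabilizers.

The graph $N\backslash\X''$ has finitely many edges. So all its components are finite, and all but finitely many are points. Since $N$ acts freely on $\X''$, the stabilizer of a component of $\X''$ is a quotient of the fundamental group of the corresponding component of $N\backslash\X''$. Thus the vertex stabilizers in the tree are finitely generated, and they are trivial outside finitely many orbits.

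By Bass--Serre theory, $N$ is the free product of finitely many finitely generated groups and a free group. This proves Theorem \ref{split}. \qed

\section{Proof of Theorems \ref{finite} and \ref{extension}}

Let $\Gamma$ be as in Theorem \ref{finite}, regarded as a subgroup of its pro-$p$ completion $\Phi$. Closed subgroups of a free pro-$p$ group are free pro-$p$, and an open subgroup of index $\iota$ in one of rank $r$ has rank $1+\iota(r-1)$; see \cite{RZ}. Put $\Phi_0=\Phi$, let $\Phi_{j+1}$ be the Frattini subgroup of $\Phi_j$, and put $\Gamma_j=\Gamma\cap\Phi_j$.

The following observations are essentially known; compare \cite{Bau,BR,Reid}.

\begin{lem}\label{basic}
\begin{enumerate}
\item The groups $\Gamma_j$ form an RFRS chain.
\item A finitely generated non-abelian subgroup $Q\subset\Gamma$ has $b_1^{(2)}(Q)\ge1$.
\item $\Gamma$ does not contain $\Z^2$.
\end{enumerate}
\end{lem}

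\begin{proof}
(1) The map $\Gamma_j\to\Phi_j/\Phi_{j+1}$ factors through the abelianization of $\Phi_j$, which is torsion-free.

(2) The closure of $Q$ is free pro-$p$ of finite rank $r\ge2$. Intersect its Frattini series with $Q$ to obtain a chain of normal subgroups $Q_j$, of finite index $\iota_j$ and with trivial intersection. The group $Q_j$ maps to $\Z_p^{1+\iota_j(r-1)}$ with dense image, so $b_1(Q_j)\ge\iota_j(r-1)$. For such a chain in any finitely generated group,
$$b_1^{(2)}(Q)\ge\limsup_j\ b_1(Q_j)/\iota_j$$
by L\"uck and Osin \cite[Theorem 1.1]{LO}.

(3) Suppose $\Z^2\subset\Gamma$. Its closure is abelian and free pro-$p$, so it is $\Z_p$. The lower central quotients $\Phi/\gamma_k\Phi$ are torsion-free and separate points, so this $\Z_p$ injects into one of them. The image $\overline\Gamma$ of $\Gamma$ in that quotient is finitely generated nilpotent, and the quotient is its pro-$p$ completion. Pro-$p$ completion preserves injections of finitely generated nilpotent groups. Hence the closure of $\Z^2\subset\overline\Gamma$ is $\Z_p^2$, a contradiction.
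\end{proof}

\textbf{Proof of Theorem \ref{finite}, part 1.}
Theorem \ref{split} gives $H=\Gamma_i$ and $\varphi:H\to\Z$ with kernel $N$. By Grushko's theorem,
$$N=P_1*\dots*P_k*F',$$
where $F'$ is free and each $P_j$ is finitely generated, freely indecomposable, and not free. By the Kurosh subgroup theorem, every automorphism of $N$ permutes the conjugacy classes of the $P_j$.

Suppose $k\ge1$, and choose $t\in H$ with $\varphi(t)=1$. Some element $ut^a$, with $u\in N$ and $a\ge1$, normalizes $P_1$. So $\Gamma$ contains a group $Q=P_1\rtimes\Z$. The subgroups $P_1\rtimes b\Z$ have index $b$ and a bounded number of generators. Since $b_1^{(2)}$ is multiplicative in the index and is at most the number of generators, $b_1^{(2)}(Q)=0$. By Lemma \ref{basic}(2), $Q$ is abelian. As $P_1$ is non-trivial and torsion-free, this contradicts Lemma \ref{basic}(3). Hence $N$ is free.

\medskip
\textbf{Part 2.}
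By part 1, $H$ has cohomological dimension at most two. So does the torsion-free group $\Gamma$, by Serre's theorem \cite[VIII.3.1]{Br}. Feighn and Handel \cite{FH} proved that every finitely generated subgroup of a free-by-cyclic group is finitely presented, whatever the rank of the free group. The same is then true of $\Gamma$.

Put $N_0=\Gamma$, and let $N_{j+1}$ be the kernel of $N_j\to H_1(\Gamma_j;\Z)/\mathrm{torsion}$. This makes sense because $N_j\subset\Gamma_j$, by induction and Lemma \ref{basic}(1). Each $N_j/N_{j+1}$ is free abelian of finite rank, and $N_{i+1}\subset N$ is free. Refine this to a subnormal series
$$\Gamma=J_0\supset J_1\supset\dots\supset J_l$$
with infinite cyclic quotients and with $J_l$ free.

Every finitely generated subgroup $Q\subset J_j$ has a finite classifying space, by downward induction on $j$. This is clear for $j=l$. If $j<l$ and $Q\not\subset J_{j+1}$, then $Q$ is a finitely presented group mapping onto $\Z$ with kernel in $J_{j+1}$. By Bieri and Strebel \cite[Theorem A]{BS}, $Q$ is an HNN extension whose base and associated subgroups are finitely generated and lie in this kernel. These have finite classifying spaces, so $Q$ has one too.

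\medskip
\textbf{Part 3.}
Let $\iota=[\Gamma:H]$, and let $r$ be the rank of the finitely generated $\Q[t^{\pm1}]$-module $H_1(N;\Q)$. Compute the Euler characteristic of $H$ from its infinite cyclic cover. Since $N$ is free, this gives $\chi(H)=-r$.

The subgroup $H(k)=\varphi^{-1}(p^k\Z)$ has
$$b_1(H(k))=1+\dim_\Q\ H_1(N;\Q)/(t^{p^k}-1)=p^kr+O(1).$$
It is also subnormal of $p$-power index in $\Gamma$, so its pro-$p$ completion is an open subgroup of index $p^k\iota$ in $\Phi$. Therefore $b_1(H(k))=1+p^k\iota(m-1)$. Letting $k$ grow gives $r=\iota(m-1)$, and so $\chi(\Gamma)=1-m$.

Since $b_1(\Gamma)=m$, it follows that $b_2(\Gamma)=0$. A group of cohomological dimension at most two has torsion-free $H_2$ and no higher homology. This completes the proof. \qed

\medskip
\textbf{Proof of Corollary \ref{model}.}
The group $\Gamma$ has the same nilpotent quotients as $F$, hence the same first homology and the same pro-$p$ completion. It is residually free nilpotent, hence residually $p$. Apply Theorem \ref{finite}. \qed

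\medskip
\textbf{Proof of Theorem \ref{extension}.}
Put $G=\pi_1(M)$, so that $H_2(G;\Q)=0$. Adjoin free generators to $\pi_1(S)$ to obtain a homomorphism $F\to G$ which is an isomorphism on first rational homology. (If $b_1(G)=0$, then $\pi_1(S)$ is trivial and there is nothing to prove.)

For all but finitely many primes $p$, this map is an isomorphism on $H_1(\,\cdot\,;\Z/p)$, and $H_2(G;\Z/p)=0$. For such a prime it induces an isomorphism of pro-$p$ completions \cite{St}. Let $\Gamma$ be the image of $G$ in its completion. Theorem \ref{finite} applies to $\Gamma$, and $H_1(F;\Q)\cong H_1(\Gamma;\Q)$. It suffices to extend representations from $F$ to $\Gamma$.

\smallskip
\emph{A square system of equations.}
Choose generators $x_1,\dots,x_d$ of $\Gamma$, the first $m$ being the images of the generators of $F$. By Theorem \ref{finite}(2), the relation module is finitely generated and stably free over $\Z\Gamma$. Adding a generator which is trivial in $\Gamma$ adds a free summand to it. So the relation module may be assumed free, and its rank is then $d-1+\chi(\Gamma)=d-m$.

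Choose relators $r_1,\dots,r_{d-m}$ which represent a basis, and put
$$\Pi=\langle x_1,\dots,x_d\mid r_1,\dots,r_{d-m}\rangle.$$
The kernel $P$ of $\Pi\to\Gamma$ is perfect, by the choice of the $r_j$. Since $\Gamma$ is finitely presented, $P$ is the normal closure of finitely many words $y_1,\dots,y_e$.

\smallskip
\emph{Isolating the desired solutions.}
Embed $K$ in a unitary group and use the operator norm. For $x\in K^d$ put $\delta(x)=\max_j\|y_j(x)-1\|$. In $\Pi$, each $y_j$ is a product of commutators of products of conjugates of the $y_k^{\pm1}$. For unitary matrices,
$$\|[a,b]-1\|\le2\,\|a-1\|\,\|b-1\|.$$
Hence $\delta\le c\,\delta^2$ on $\Hom(\Pi,K)$, for some constant $c>0$.

Let $\Omega\subset K^d$ be the open set where $\delta<1/(2c)$. It is invariant under conjugation. The points of $\Hom(\Pi,K)$ in its closure have $\delta=0$, so they are exactly the points of $\Hom(\Gamma,K)$.

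For $a\in K^m$, let $\Omega_a=\{x'\in K^{d-m}:(a,x')\in\Omega\}$. The relators define a map
$$R_a:\Omega_a\longrightarrow K^{d-m}.$$
The value $1$ is never taken on the frontier of $\Omega$. So $R_a$ has a local degree over $1$, and this is independent of $a$ because $K^m$ is connected. If the degree is non-zero, every $a$ extends to $\Gamma$.

\smallskip
\emph{Computing the degree.}
Take $a=1$. Then $R_1$ is equivariant for conjugation by a maximal torus $T$. The fixed set in $K^{d-m}$ is $T^{d-m}$. Its normal bundle is equivariantly trivial, with fiber $(\mathfrak k/\mathfrak t)^{d-m}$ and non-zero Euler class $\varepsilon\in H_T^*(\mathrm{pt};\mathbb R)$.

The local degree is the integral of $R_1^*\tau$, where $\tau$ is an equivariant Thom form of the point $1$ with support so small that $R_1^*\tau$ has compact support in $\Omega_1$. On $T^{d-m}$, the class of $\tau$ restricts to $\varepsilon$ times the Thom class of $1$. In the localization formula \cite{AB} the two factors $\varepsilon$ cancel. So the degree of $R_1$ equals that of its restriction
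$$\Omega_1\cap T^{d-m}\longrightarrow T^{d-m}.$$

On $T^{d-m}$ the relators define the homomorphism given by their matrix $E$ of exponent sums in $x_{m+1},\dots,x_d$. Its kernel consists of abelian representations of $\Pi$. These kill the perfect group $P$, so the whole kernel lies in $\Omega_1$. The cokernel of $E$ is that of $H_1(F;\Z)\to H_1(\Gamma;\Z)$, which is finite. The degree is therefore $(\det E)^{\dim T}\ne0$. \qed

\section{Surgery and the proof of Theorem \ref{slice}}

All framings below are stable. Three classical results are used.

\begin{itemize}
\item[(S1)] A compact framed manifold of dimension $2q+1\ge5$, whose boundary is a sphere, can be made contractible by framed surgeries in its interior. If it is already $(q-1)$-connected, only surgeries on $q$-spheres are needed \cite[\S\S 5--6]{KM}.
\item[(S2)] A compact contractible smooth manifold of dimension at least five, whose boundary is a standard sphere, is diffeomorphic to a disk \cite[\S 9]{Mil2}.
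\item[(S3)] For $q\ge2$, homotopic embeddings of $S^q$ in the interior of a simply connected $(2q+1)$-manifold are isotopic \cite{Hae}.
\end{itemize}

Let $L$ be an $n$-link with $m$ components, where $n\ge2$ is even. Write $n+3=2q+1$, so that $q\ge2$. Choose tubular neighborhoods $L_i\times D^2$, and let $X$ be the exterior and $G=\pi_1(X)$.

By Alexander duality, $H_1(X;\Z)=\Z^m$ with the meridians as a basis, and $H_2(X;\Z)=0$. Thus $H_2(G;\Z)=0$, and Corollary \ref{model} applies to a choice of meridians $F\to G$. It gives a map $f:X\to B$, onto on fundamental groups, where $B$ is a finite aspherical complex with
\begin{equation}\label{homB}
H_1(B;\Z)=\Z^m,\qquad H_j(B;\Z)=0\quad(j\ge2).
\end{equation}
The images $\mu_i:S^1\to B$ of the meridians form a basis of $H_1(B;\Z)$, and they normally generate $\pi_1(B)$.

\medskip
\textbf{Step 1: Disjoint framed manifolds bounded by $L$.}
Attach a $2$-cell to $B$ along each $\mu_i$. The resulting complex $B^+$ is simply connected and acyclic, so it is contractible.

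Since $B$ is aspherical and $L_i$ is simply connected, $f$ may be assumed to be $(x,\theta)\mapsto\mu_i(\theta)$ on $L_i\times S^1$. Extend it to $S^{n+2}\to B^+$ by projecting $L_i\times D^2$ to the $i$-th cell. Then extend it over $D^{n+3}$, transversally to the centers of the cells.

The preimages of the centers are disjoint $(n+1)$-manifolds $V_i\subset D^{n+3}$, with $\partial V_i=L_i$ and with tubular neighborhoods $V_i\times D^2$. After a radial homotopy in the cells, the exterior $W_0$ of these neighborhoods maps to $B$, by $\mu_i$ on $V_i\times S^1$. The standard framing of $D^{n+3}$ induces a framing of $V_i$. On $V_i\times D^2$ it may be taken to be the product of that framing with the framing of $D^2$.

\medskip
\textbf{Step 2: Replacing them by disks.}
Each $V_i$ is framed bordant, relative to its boundary, to a disk $\Delta_i$. For $n\ge4$ this follows from (S1) and (S2).

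For $n=2$, the framing extends over a $3$-disk capping off $V_i$, since $\pi_2(SO)=0$. The homomorphism $J:\pi_3(SO)\to\pi_3^s$ is onto, so the extension can be chosen to make the capped manifold framed null-bordant. This gives the required bordism.

Let $U_i$ be these bordisms, and put
$$W=W_0\cup\bigcup_i\,(U_i\times S^1),\qquad W^+=W\cup\bigcup_i\,(\Delta_i\times D^2).$$
The first gluing is along $V_i\times S^1$, and the second is along $\Delta_i\times S^1$. Give $S^1$ its framing as the boundary of $D^2$. Then $W^+$ is a framed manifold with boundary $S^{n+2}$, and in it $L$ bounds the disjoint disks $\Delta_i\times0$, extended by collars. The map to $B$ extends over $W$, by $\mu_i$ on $U_i\times S^1$.

All remaining surgeries take place in the interior of $W$, so they leave these disks intact.

\medskip
\textbf{Step 3: Surgery below the middle dimension.}
Because $B$ is a finite complex, finitely many framed surgeries make $W\to B$ a $q$-connected map \cite[Theorem 1.2]{Wall}. Whenever this map is $q$-connected, the following holds:
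\begin{equation}\label{star}
W^+\text{ is }(q-1)\text{-connected, and }\pi_q(W)\to\pi_q(W^+)\text{ is onto.}
\end{equation}

To see this, note that $\pi_1(W)\cong\pi_1(B)$, and that $W^+$ is obtained from $W$ by attaching $2$-handles along the meridians. So $W^+$ is simply connected. Since the meridians form a basis of $H_1(W;\Z)$, also $H_j(W;\Z)\cong H_j(W^+;\Z)$ for $j\ge2$. By (\ref{homB}), these groups vanish for $2\le j<q$.

Moreover, both maps in
$$\pi_{q+1}(B,W)\longrightarrow H_{q+1}(B,W;\Z)\longrightarrow H_q(W;\Z)$$
are onto, the first by the relative Hurewicz theorem and the second by (\ref{homB}). The composite factors through $\pi_q(W)$. Since $H_q(W;\Z)\cong H_q(W^+;\Z)\cong\pi_q(W^+)$, this proves (\ref{star}).

\medskip
\textbf{Step 4: Surgery in the middle dimension.}
By (S1), a finite sequence of framed surgeries on $q$-spheres makes $W^+$ contractible. By (\ref{star}) and general position, the first sphere is homotopic to a sphere embedded in the interior of $W$. By (S3) and isotopy extension, it can be moved there together with its framed neighborhood. So the first surgery can be performed in $W$.

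Since $\pi_q(B)=0$, the map to $B$ extends over the trace of this surgery. The trace is obtained from either end by attaching one $(q+1)$-handle. Thus the new map $W\to B$ is again $q$-connected, and (\ref{star}) holds again. By induction the entire sequence of surgeries can be performed in $W$.

Now $W^+$ is contractible. By (S2) there is a diffeomorphism $h:W^+\to D^{n+3}$, which may be chosen to preserve the orientation of the boundary $S^{n+2}$. By the disk theorem, after an isotopy $h$ is the identity on a ball in $S^{n+2}$ containing $L$. The images under $h$ of the disks of Step 2 are slice disks for $L$. \qed

\section{Homotopy theoretic reformulation}

A space $E$ is \emph{local} if, for every finite CW pair $(X,A)$ with $X/A$ contractible, each map $A\to E$ extends over $X$, uniquely up to homotopy relative to $A$. The Vogel localization $EY$ is a local space which is an increasing union of finite complexes $X\supset Y$ with $X/Y$ contractible \cite{LD}. Its fundamental group is $\widehat F$ \cite{Lev}.

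\medskip
\textbf{Proof of Theorem \ref{vogel}.}
Let $X$ be one of these finite complexes, and put $G=\pi_1(X)$. The inclusion $Y\subset X$ is a homology equivalence, and the image of $F$ normally generates $G$. Corollary \ref{model} gives a finite classifying space $B$ for $G/\gamma_\omega G$. Using a mapping cylinder, arrange that $B\supset Y$ and that $X\to B$ is the identity on $Y$.

The quotient $B/Y$ is simply connected and acyclic, so it is contractible. Hence $Y\to EY$ extends over $B$. By uniqueness, the inclusion $X\subset EY$ is homotopic relative to $Y$ to the composite
$$X\longrightarrow B\longrightarrow EY.$$
So the inclusion kills $\pi_j(X)$ for all $j\ge2$. As $X$ was arbitrary, $EY$ is aspherical. It follows that
$$H_*(\widehat F;\Z)=H_*(EY;\Z)=H_*(Y;\Z).$$

The inclusion also kills $\gamma_\omega G$. By Stallings' theorem, $G/\gamma_kG\cong\widehat F/\gamma_k\widehat F$ for all $k$. Thus an element of $G$ whose image lies in $\gamma_\omega\widehat F$ belongs to $\gamma_\omega G$, and its image is trivial. Every element of $\widehat F$ comes from some such $G$, so $\gamma_\omega\widehat F=1$. \qed

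\medskip
\textbf{Proof of Corollary \ref{shb}.}
(1) By Milnor \cite{Mil1}, the longitudes lie in $\gamma_\omega G$, and a choice of meridians $F\to G$ induces isomorphisms on all lower central quotients. So Corollary \ref{model} applies to $\Gamma=G/\gamma_\omega G$. In the five-term exact sequence, $H_2(\Gamma;\Z)=0$ maps onto $\gamma_\omega G/\gamma_{\omega+1}G$. This proves the first assertion.

Let $M_L$ be the result of zero-framed surgery on $L$. Since the longitudes die in $\Gamma$, there is a map $M_L\to B$. As in the preceding proof, there is a map $B\to EY$ relative to $Y$. The composite sends the meridians to the generators of $F\subset\widehat F$, and it sends $[M_L]$ to zero in $H_3(\widehat F;\Z)$. A link which admits such a map is concordant to a sublink of a homology boundary link \cite{Lev}; see also \cite{LMO}.

(2) Every $n$-link is the closure of a disk link. The exterior of a disk link maps to $EY$, extending the inclusion of the meridians $Y$. Le Dimet's invariant \cite{LD} compares the restriction of this map to the boundary $\#_m(S^1\times S^n)$ with the corresponding map for the trivial disk link. When the invariant vanishes, the closure is concordant to a sublink of a homology boundary link \cite{LMO}.

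For $n\ge2$ the boundary has fundamental group $F$, and the two maps agree on it. They are homotopic because $EY$ is aspherical. \qed

\medskip
For $n\ge2$, then, the homotopy-theoretic part of Le Dimet's description of concordance is trivial. What remains in odd dimensions is the homology surgery of $\Z\widehat F\to\Z$. Those surgery groups are not computed here.

\end{document}
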